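\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qtr}{\mathbb{Q}_{\rm tr}}
\newcommand{\sx}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Harr}{Harr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}

\title{Rational Milnor $K$-Theory Is Not Koszul}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\footnotetext{\textit{Mathematics Subject Classification}. 19D45, 16S37, 14F42.}
\footnotetext{\textit{Keywords and phrases}. Milnor $K$-theory, Koszul algebra, motivic cohomology, regulator, homology of general linear groups.}

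\begin{abstract}
Let $F$ be a field and $A(F)=\bigoplus_n K_n^M(F)\otimes\Q$. This algebra is quadratic by definition. The Koszulity problem asks whether its higher syzygies are all linear, i.e.\ whether $\Tor_i^{A(F)}(\Q,\Q)_n=0$ for $i\ne n$. We answer it negatively in characteristic zero. If $F$ is finitely generated or algebraically closed, of transcendence degree $d$ over $\Q$, then $\Tor_3^{A(F)}(\Q,\Q)_n$ is infinite-dimensional for $4\le n\le d+2$. Thus neither $A(\Q(x,y))$ nor $A(\C)$ is Koszul. By a theorem of Galatius, Kupers and Randal-Williams, it follows that the $A(\C)$-module $\bigoplus_n H_{n+1}(GL_n(\C),GL_{n-1}(\C);\Q)$ is not generated in bounded degrees.
\end{abstract}

\section{Introduction}

Let $k$ be a field and $B=\bigoplus_{n\ge0}B_n$ be a graded $k$-algebra with $B_0=k$. We refer to $n$ as the weight and put
\[
H_{i,n}(B)=\Tor_i^B(k,k)_n .
\]
$B$ is called quadratic if it has generators of weight one and relations of weight two. This means that $H_{i,n}(B)=0$ whenever $i\le2$ and $n\ne i$. $B$ is called Koszul if the same vanishing holds for all $i$. The first obstructions to the Koszulity of a quadratic algebra are therefore the groups $H_{3,n}(B)$ with $n\ge4$.

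For a field $F$, the Milnor ring $K_*^M(F)$ is the tensor algebra of $F^\times$ modulo the Steinberg relations $a\otimes(1-a)$. Thus $K_*^M(F)\otimes k$ is quadratic, and the Koszulity problem asks whether it is Koszul.

For $k=\mathbb{F}_\ell$, the problem goes back to Positselski and Vishik \cite{PV}, who related it to the Bloch--Kato conjecture. Positselski conjectured a positive answer \cite{Po1} and proved the following case.

\begin{theorem}[{Positselski \cite{Po3}}]\label{t1.1}
If $F$ is a number field containing a primitive $\ell$-th root of unity, then $K_*^M(F)/\ell$ is Koszul.
\end{theorem}

This article deals with $k=\Q$. We write
\[
A(F)=K_*^M(F)\otimes\Q,\qquad H_{i,n}(F)=H_{i,n}(A(F)).
\]
In positive characteristic, $A(F)$ is expected to be Koszul, because this would follow from the Beilinson--Parshin conjecture and the $K(\pi,1)$ conjecture for mixed Tate motives (see \cite{Po2}). If $F$ is algebraic over $\Q$, then $A(F)$ vanishes in weights $\ge2$ and is Koszul for trivial reasons. For a general field, the third homology of $A(F)$ has a meaning in the homology of general linear groups. Consider the graded $A(F)$-module
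\[
N(F)=\bigoplus_{n\ge1}H_{n+1}(GL_n(F),GL_{n-1}(F);\Q).
\]

\begin{theorem}[{Galatius, Kupers and Randal-Williams \cite[Theorem B]{GKR}}]\label{t1.2}
Let $F$ be an infinite field and $n\ge5$. Then $(\Q\otimes_{A(F)}N(F))_n$ is isomorphic to $\Harr_3(A(F))_n$, the weight $n$ part of the third Harrison homology of $A(F)$.
\end{theorem}

In particular, $N(F)$ is generated in bounded degrees if $A(F)$ is Koszul. As far as we know, no field was known for which either property fails. We will prove the following theorem.

\begin{theorem}\label{t1.3}
Let $F$ be a field of characteristic zero and of transcendence degree $d\le\infty$ over $\Q$. Assume that $F$ is either finitely generated or algebraically closed. Then $H_{3,n}(F)$ is infinite-dimensional for every integer $n$ with $4\le n\le d+2$. Consequently $A(F)$ is not Koszul if $d\ge2$.
\end{theorem}

The idea is to map $H_{3,n}(F)$ onto a quotient of a motivic cohomology group, either of $F$ or of a residue field of $F$, and to detect this quotient by holomorphic forms. The first step uses the semi-local simplices of Suslin and Voevodsky \cite{SV}. The second uses classes constructed by Deninger \cite{Dn}.

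The motivic cohomology groups which occur are those next to Milnor $K$-theory. Bolbachan \cite{Bo} identified them with cohomology groups of Goncharov's polylogarithmic complexes, which gives another link between them and relations among Steinberg symbols. The appearance of elliptic curves in a problem about logarithmic forms also has a precedent in an example of Brown and Duhr \cite{BD}. Neither result is used below.

Theorem \ref{t1.3} is proved in Section 2, as a consequence of Theorems \ref{t2.5} and \ref{t2.7}. Section 3 treats the higher homology groups and the module $N(F)$, and explains why the method says nothing about the conjecture for $k=\mathbb{F}_\ell$.

\section{Main results}

From now on all fields have characteristic zero. A ring is called essentially smooth if it is a localization of a smooth $\Q$-algebra. If $Y$ is a smooth $\Q$-scheme or an essentially smooth ring, we write $H^{i,n}(Y)=H^i(Y,\Q(n))$ for its motivic cohomology, and
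\[
A_n(Y)=H^{n,n}(Y),\qquad A(Y)=\bigoplus_{n\ge0}A_n(Y),\qquad M_n(Y)=H^{n-1,n}(Y).
\]
The algebra $A(Y)$ is graded-commutative. The class of a unit $f$ is denoted by $\{f\}\in A_1(Y)$. We use freely the Gysin sequence and the transfers along finite \'etale maps (see \cite{MVW}). The next theorem shows that the notation $A(F)$ agrees with that of Section 1.

\begin{theorem}\label{t2.1}
Let $R$ be an essentially smooth semi-local domain with fraction field $K$.

$(1)$ {\rm(Voevodsky \cite[Section 4]{Vo})} The group $H^{n-i,n}(R)$ is the $i$-th homology group of the complex $\Qtr(\Gm^{\wedge n})(\Spec R\times\Delta^\bullet)$; thus it is zero for $i<0$. The maps $H^{i,n}(R)\to H^{i,n}(K)$ are injective.

$(2)$ {\rm(Elbaz-Vincent and M\"uller-Stach \cite{EM}, Kerz \cite{Ke})} $A(R)$ is the tensor algebra of $R^\times\otimes\Q$ modulo the elements $a\otimes(1-a)$ with $a,1-a\in R^\times$.
\end{theorem}

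\begin{defn}\label{d2.2}
Let $S$ be an essentially smooth local domain, e.g.\ a finitely generated field. Let $S\sx q$ be the semi-local ring of
\[
\Delta_S^q=\Spec S[t_0,\ldots,t_q]/(t_0+\cdots+t_q-1)
\]
at the closed points of its $q+1$ vertices. The cosimplicial operators send vertices to vertices, so $S\sx\bullet$ is a simplicial $S$-algebra with $S\sx0=S$. Define
\[
I_n(S)=\coker\big(d_0-d_1:M_n(S\sx1)\to M_n(S)\big)=\pi_0M_n(S\sx\bullet).
\]
\end{defn}

\begin{defn}\label{d2.3}
Let $U$ be a smooth connected variety over $\Q$, with function field $L$. It need not be geometrically connected. Put $\Omega^m(L)=H^0(X_\C,\Omega^m)$, where $X$ is a smooth projective model of $L$ and $X_\C=X\times_\Q\C$. This finite-dimensional space depends only on $L$, and its elements are regular forms on $U_\C$.

The step $m+2$ of the Hodge filtration is zero on $H^j(U(\C),\C)$ for $j\le m+1$. Hence Beilinson's regulator \cite{Be} takes the form
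\[
M_{m+2}(U)\to H^{m+1}_{\mathcal D}(U_\C,\R(m+2))\simeq H^m(U(\C),\R(m+1))\subset H^m(U(\C),\C).
\]
The last group has weights $\ge m$, and the summand of type $(m,0)$ in Deligne's functorial bigrading is $\Omega^m(L)$ (see \cite[1.2.11 and 3.2]{De}). Composing the regulator with the projection onto this summand, we obtain
\[
\rho:M_{m+2}(U)\to\Omega^m(L).
\]
It commutes with pull-back along all morphisms of smooth varieties. Shrinking $U$, we get a map $\rho:M_{m+2}(L)\to\Omega^m(L)$.
\end{defn}

\begin{theorem}[{Deninger \cite{Dn}}]\label{t2.4}
For every $m\ge1$ there are an elliptic curve $C$ over a number field and a class $\xi\in H^{m+1}(C^m,\Q(m+2))$ such that $\rho(\xi)\ne0$.
\end{theorem}

Deninger's result is more precise. Let $\psi$ be a Hecke character of infinity type $(m,0)$ of an imaginary quadratic field. Its motive is a summand of $h^m(C^m)$ for a curve $C$ with complex multiplication, and has Hodge types $(m,0)$ and $(0,m)$. For each $l\ge0$ he constructs a class of degree $m+1$ and weight $m+l+1$ on this motive, whose regulator is the non-zero value $L'(\bar\psi,-l)$ times a generator of the Betti cohomology. We need only the non-vanishing for $l=1$.

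The main results of this section are Theorem \ref{t2.5} and Theorem \ref{t2.7}.

\begin{theorem}\label{t2.5}
$(1)$ Let $S$ be an essentially smooth local domain and $n\ge1$. Then
\[
\pi_0A_n(S\sx\bullet)=\pi_1A_n(S\sx\bullet)=0,\qquad \pi_2A_n(S\sx\bullet)\simeq I_n(S).
\]
The isomorphism is natural for local homomorphisms.

$(2)$ For a finitely generated field $L$ and $n\ge3$, there is a surjection $H_{3,n}(L)\to I_n(L)$, natural in $L$.
\end{theorem}

\begin{proof}
Put $Y^q=\Spec S\sx q$. Steps 1 and 2 are the rational contraction argument of \cite[Section 9]{SV}. We give it in full because $S$ need not be a field.

\bigskip
Step 1. For $0\le i\le q$, let $\psi_i:\Delta^{q+1}\to\Delta^q\times\Af^1$ be the affine map which sends the vertex $v_j$ to $(v_j,0)$ if $j\le i$, and to $(v_{j-1},1)$ if $j>i$. It induces a map $Y^{q+1}\to Y^q\times\Af^1$. For any presheaf $G$ of vector spaces, the prism operator $h=\sum_i(-1)^i\psi_i^*$ is a chain homotopy between the two maps $G(Y^\bullet\times\Af^1)\to G(Y^\bullet)$ given by $0,1\in\Af^1$.

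Apply this to the presheaf $G(-\times\Af^1)$ and use the multiplication $\Af^1\times\Af^1\to\Af^1$. We find that $G(Y^\bullet)\to G(Y^\bullet\times\Af^1)$ is a homotopy equivalence. By induction, so is $G(Y^\bullet)\to G(Y^\bullet\times\Delta^r)$ for every $r$.

\bigskip
Step 2. We will show that $\Qtr(\Gm^{\wedge n})(Y^\bullet)$ is acyclic.

Let $e=(1,\ldots,1)$ and define $c:\Af^n\times\Af^1\to\Af^n$ by $c(x,t)=e+t(x-e)$. On the complex of finite correspondences $\Qtr(\Af^n)(Y^\bullet)$, the operator
\begin{equation}\label{q1}
Z\mapsto h\big(c\circ(Z\times{\rm id}_{\Af^1})\big)
\end{equation}
is a homotopy between the identity and the endomorphism induced by the constant map $e$.

The subcomplex $\Qtr(\Gm^n)(Y^\bullet)$ consists of the correspondences whose supports avoid the coordinate hyperplanes. A support is finite over the base, so this condition can be tested over the closed points of the base. Over a closed point of $Y^{q+1}$, the coordinate $t$ of $\psi_i$ is $0$ or $1$, and then $c(x,t)$ is $e$ or $x$. Hence the operator \eqref{q1} preserves the subcomplex.

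Since $n\ge1$, the presheaf $\Qtr(\Gm^{\wedge n})$ is a direct summand of $\Qtr(\Gm^n)$ on which the constant map acts as zero. The assertion follows.

\bigskip
Step 3. By Steps 1 and 2, the double complex $\Qtr(\Gm^{\wedge n})(Y^\bullet\times\Delta^\bullet)$ has acyclic total complex. By Theorem \ref{t2.1}(1), we get a first quadrant spectral sequence
\[
E^2_{q,i}=\pi_qH^{n-i,n}(S\sx\bullet)\Longrightarrow0 .
\]
Thus $E^2_{0,0}=E^2_{1,0}=0$, and $d^2:E^2_{2,0}\to E^2_{0,1}$ is an isomorphism. This proves (1).

The algebras $A(L\sx q)$ are quadratic by Theorem \ref{t2.1}(2). Hence (2) follows from (1) and Lemma \ref{l2.6} below, applied to $B^{[q]}=A(L\sx q)$ and $\Lambda=\Q$.
\end{proof}

\begin{lemma}\label{l2.6}
Let $B=B^{[\bullet]}$ be a simplicial graded $\Q$-algebra such that every $B^{[q]}$ is quadratic. Let $\Lambda$ be a quadratic algebra contained in $B$ as a constant simplicial subalgebra. Assume that $\pi_0(B/\Lambda)=\pi_1(B/\Lambda)=0$, and put $P=\pi_2(B/\Lambda)$. Then, for $n\ge3$, there is a natural surjection
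\[
H_{3,n}(B^{[0]})\to\big(P/(\Lambda_+P+P\Lambda_+)\big)_n ,
\]
where $\Lambda_+$ is the part of $\Lambda$ of positive weight.
\end{lemma}

\begin{proof}
The weight $n$ parts of the reduced bar complexes of the $B^{[q]}$ form a double complex, with $((B^{[q]}_+)^{\otimes i})_n$ in bidegree $(i,q)$. Let $D$ be its total complex. Since $n\ge3$, we have $H_{i,n}(B^{[q]})=0$ for $i\le2$. Hence $H_3(D)=\pi_0H_{3,n}(B^{[\bullet]})$, which is a quotient of $H_{3,n}(B^{[0]})$.

Let $D^{(s)}\subset D$ be the subcomplex spanned by the tensors in which all factors, with at most $s$ exceptions, belong to $\Lambda_+$. The part of bar degree $i$ of $D^{(s)}/D^{(s-1)}$ is zero for $i<s$. For $i\ge s$ it is the weight $n$ part of a sum of tensor products of $s$ copies of $B/\Lambda$ and $i-s$ copies of $\Lambda_+$. By the Eilenberg--Zilber and K\"unneth theorems, it has no homotopy in simplicial degrees $<2s$. Therefore $D^{(s)}/D^{(s-1)}$ has no homology in degrees $<3s$. It follows that
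\[
H_3(D/D^{(0)})=H_3(D^{(1)}/D^{(0)}).
\]

Compute the right-hand side by taking simplicial homotopy first. The only term of total degree $3$ is $P_n$, in bidegree $(1,2)$. The only differential which affects it is the bar differential from the term $(\Lambda_+\otimes P\oplus P\otimes\Lambda_+)_n$ in bidegree $(2,2)$. Hence
\[
H_3(D/D^{(0)})=\big(P/(\Lambda_+P+P\Lambda_+)\big)_n .
\]
Finally, $H_2(D^{(0)})=H_{2,n}(\Lambda)=0$, so $H_3(D)\to H_3(D/D^{(0)})$ is surjective.
\end{proof}

A purely transcendental field $L$ has $\Omega^m(L)=0$ for $m\ge1$, so the map $\rho$ detects nothing on $L$ itself. The next theorem allows us to use its residue fields instead.

\begin{theorem}\label{t2.7}
Let $\mathcal O$ be an essentially smooth discrete valuation ring with fraction field $F$ and residue field $E$. For $n\ge4$ there is a surjection
\[
H_{3,n}(F)\to\coker\big(I_{n-1}(\mathcal O)\to I_{n-1}(E)\big).
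\]
\end{theorem}

\begin{proof}
Fix a uniformizer $u$ of $\mathcal O$. For each $q$, write
\[
R=\mathcal O\sx q,\qquad \bar R=R/uR=E\sx q,\qquad B^{[q]}=A(R[1/u]).
\]
Then $B=B^{[\bullet]}$ is a simplicial graded algebra with $B^{[0]}=A(F)$. We will apply Lemma \ref{l2.6} to it.

\bigskip
Step 1. By Theorem \ref{t2.1}(1), the Gysin sequence gives exact sequences
\begin{equation}\label{q2}
0\to A_j(R)\to B_j^{[q]}\xrightarrow{\ \partial\ }A_{j-1}(\bar R)\to0,
\end{equation}
where $\partial(\{u\}b)=\bar b$ for $b\in A(R)$.

The element $u$ lies in the Jacobson radical of $R$, so every lift of a unit of $\bar R$ is a unit. Thus both the generators and the Steinberg relations of $A(\bar R)$ lift to $A(R)$. By Theorem \ref{t2.1}(2), the map $A(R)\to A(\bar R)$ is surjective, and its kernel $J$ is generated by its weight one part $J_1$.

In particular, $B^{[q]}=A(R)+\{u\}A(R)$. The formula $\partial(a+\{u\}b)=\bar b$ now shows that $\partial$ commutes with the simplicial operators.

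\bigskip
Step 2. We will show that $B^{[q]}$ is quadratic.

By Step 1 it is generated in weight one. Let $\tilde B$ be the algebra with the same generators and only the relations of weight two. The map $\tilde B\to B^{[q]}$ is surjective, and it is bijective in weights $\le2$. Hence $\tilde B$ is graded-commutative and $\{u\}^2=0$ in $\tilde B$. Since $A(R)$ is quadratic, its inclusion in $B^{[q]}$ lifts to an inclusion in $\tilde B$, and $\tilde B=A(R)+\{u\}A(R)$.

If $b\in J_1$, then $\{u\}b$ has weight two and zero residue, so it lies in $A_2(R)$ by \eqref{q2}. As $J=J_1A(R)$, we obtain $\{u\}J\subset A(R)$ in $\tilde B$.

Now suppose that $a+\{u\}b\in\tilde B$ maps to zero in $B^{[q]}$. Taking the residue, we find that $b\in J$. Hence $a+\{u\}b$ lies in $A(R)$, which injects into $B^{[q]}$. Thus $a+\{u\}b=0$, and $\tilde B=B^{[q]}$.

\bigskip
Step 3. We will construct simplicial linear maps $\sigma:A_{j-1}(E\sx\bullet)\to B_j$ such that
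\begin{equation}\label{q3}
\partial(\sigma(a))=a,\qquad \partial(\{u\}\sigma(a))=0 .
\end{equation}

Lift a transcendence basis of $E$ over $\Q$ to $\mathcal O$. The lifts generate a subfield $k\subset\mathcal O$ over which $E$ is finite. The ring $\mathcal O'=\mathcal O\otimes_kE$ is finite and \'etale over $\mathcal O$, and
\[
\mathcal O'/u\mathcal O'=E\otimes_kE=E\times E'',
\]
where the first projection is the multiplication map. Let $\mathfrak p$ be the maximal ideal of $\mathcal O'$ corresponding to the first factor. Choose $f\in\mathcal O'$ with $f\equiv u$ modulo $\mathfrak p^2$ and $f\equiv1$ modulo every other maximal ideal. Then $f$ is a unit of $\mathcal O'[1/u]$.

Put $R'=R\otimes_kE$. It is finite over $R$, so each of its maximal ideals contains the ideal of a vertex. Hence a polynomial in the $t_i$ with coefficients in $E$, non-zero at all vertices, is a unit of $R'$. This gives a homomorphism $\iota:E\sx q\to R'$, compatible with the simplicial operators. Define
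\[
\sigma(a)={\rm Tr}_{R'[1/u]/R[1/u]}\big(\{f\}\cdot\iota(a)\big).
\]
Finite \'etale transfers commute with base change, so $\sigma$ is simplicial.

The residue of a transfer is the transfer of the residue, which is taken on
\[
R'/uR'=\bar R\times(\bar R\otimes_EE'').
\]
Along the first factor, $\iota(a)$ reduces to $a$, and $f/u$ is a unit which reduces to $1$. Along the second factor, $f$ itself is a unit which reduces to $1$. Thus $\{f\}\iota(a)$ has residue $(a,0)$. Since $\{u\}\{f\}=\{u\}\{f/u\}$, the element $\{u\}\{f\}\iota(a)$ has residue $(0,0)$. Together with the projection formula, this proves \eqref{q3}.

\bigskip
Step 4. Let $\Lambda=\Q\oplus\Q\{u\}$. It is a quadratic algebra and a constant simplicial subalgebra of $B$. By \eqref{q2} and \eqref{q3},
\[
B/\Lambda\simeq A(\mathcal O\sx\bullet)_+\oplus\sigma\big(A(E\sx\bullet)_+\big)
\]
as simplicial vector spaces. By Theorem \ref{t2.5}(1), we have $\pi_0(B/\Lambda)=\pi_1(B/\Lambda)=0$, and $P=\pi_2(B/\Lambda)$ satisfies
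\[
P_j=I_j(\mathcal O)\oplus\sigma(I_{j-1}(E))\qquad(j\ge2).
\]
The map $\partial:P_n\to I_{n-1}(E)$ is surjective. The map $P_{n-1}\to I_{n-1}(E)$ given by $x\mapsto\partial(\{u\}x)$ is the reduction map on $I_{n-1}(\mathcal O)$, and it is zero on the other summand by \eqref{q3}. Therefore $\partial$ induces a surjection
\[
P_n/\{u\}P_{n-1}\to\coker\big(I_{n-1}(\mathcal O)\to I_{n-1}(E)\big).
\]
Left and right multiplication by $\{u\}$ agree up to sign. By Step 2 and Lemma \ref{l2.6}, the source is a quotient of $H_{3,n}(F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.3}]
Step 1. For a finitely generated field $L$, the map $\rho$ factors through $I_{m+2}(L)$.

Indeed, let $X$ be a smooth projective model of $L$. A class $\eta\in M_{m+2}(L\sx1)$ is defined on an open subset of $X\times\Af^1$ which meets $X\times\{0\}$ and $X\times\{1\}$. The form $\rho(\eta)$ extends to $X_\C\times\mathbb P^1$, so it is pulled back from $X_\C$. Hence $\rho(d_0\eta)=\rho(d_1\eta)$.

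\bigskip
Step 2. For all $m,r\ge1$, we will find a finitely generated field $L_{m,r}$ of transcendence degree $m$, and classes $\xi_1,\ldots,\xi_r\in M_{m+2}(L_{m,r})$, with the following property:
\begin{equation}\label{q4}
\begin{gathered}
\rho(\xi_1),\ldots,\rho(\xi_r)\ \text{are linearly independent over $\C$ in }\Omega^m(L)\\
\text{for every finitely generated field }L\supset L_{m,r}.
\end{gathered}
\end{equation}

Take $C$ and $\xi$ as in Theorem \ref{t2.4}. Over the field of definition of $C$, choose a smooth $m$-dimensional intersection $Z$ of hyperplane sections of $(C^m)^r$. It is connected, because $m\ge1$. Let $L_{m,r}$ be its function field, and let $\xi_j$ be the pull-back of $\xi$ by the $j$-th projection $Z\to C^m$.

The $r$ pull-backs of the non-zero form $\rho(\xi)$ are linearly independent on $(C^m)^r$. They remain so on $Z$, since restriction is injective on $H^m$ by the Lefschetz hyperplane theorem. Pull-back of forms along a dominant map is injective in characteristic zero. This proves \eqref{q4}.

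\bigskip
Step 3. Suppose that $F$ is algebraically closed. Put $m=n-2$, so that $2\le m\le d$. For any $r$, we may embed $L_{m,r}$ in $F$. Then $F$ is the directed union of its finitely generated subfields $L\supset L_{m,r}$. By Theorem \ref{t2.5}(2), there is a surjection
\[
H_{3,n}(F)=\varinjlim H_{3,n}(L)\to\varinjlim I_n(L).
\]
By Step 1 and \eqref{q4}, the classes $\xi_1,\ldots,\xi_r$ are linearly independent in every $I_n(L)$, and hence in the limit. Thus $\dim_\Q H_{3,n}(F)\ge r$ for all $r$.

\bigskip
Step 4. Suppose that $F$ is finitely generated, and write it as a finite extension of $\Q(x_1,\ldots,x_d)$. Put $m=n-3$, so that $1\le m\le d-1$, and let $g=\dim_\C\Omega^m(F)$.

Given $r$, let $E_0$ be a purely transcendental extension of $L_{m,r}$ having transcendence degree $d-1$ over $\Q$. By the primitive element theorem, $E_0$ is the function field of an irreducible hypersurface in $\Af^d_\Q$. Extend the valuation of $\Q(x_1,\ldots,x_d)$ along this hypersurface to $F$. Its valuation ring $\mathcal O$ is essentially of finite type and regular, hence essentially smooth. Its residue field $E$ is finite over $E_0$.

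By \eqref{q4}, the $\C$-span of $\rho(I_{m+2}(E))$ has dimension at least $r$. On the other hand, if $\eta\in M_{m+2}(\mathcal O)$ has reduction $\bar\eta$, then $\rho(\bar\eta)$ is the restriction of the form $\rho(\eta)\in\Omega^m(F)$ to the divisor defined by $\mathcal O$. So the image of $I_{m+2}(\mathcal O)$ contributes a subspace of dimension at most $g$. Since $m+2=n-1$, Theorem \ref{t2.7} gives
\[
\dim_\Q H_{3,n}(F)\ge\dim_\Q\coker\big(I_{n-1}(\mathcal O)\to I_{n-1}(E)\big)\ge r-g .
\]
The number $g$ does not depend on $r$. Hence $H_{3,n}(F)$ is infinite-dimensional.
\end{proof}

\section{Further remarks}

Since $A(F)$ is graded-commutative, the shuffle product makes $\bigoplus_{i,n}H_{i,n}(F)$ a connected Hopf algebra over $\Q$. It is commutative up to signs, and the elements of $H_{1,1}(F)=F^\times\otimes\Q$ are even. By \cite{MM}, it is free as a graded-commutative algebra. Its space of indecomposable elements is the Harrison homology of $A(F)$. We draw two consequences.

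\begin{prop}\label{p3.1}
Let $F$ be as in Theorem \ref{t1.3}. Then $H_{i,n}(F)$ is infinite-dimensional whenever $i\ge3$ and $0<n-i<d$. In particular, $H_{i,n}(\C)$ is infinite-dimensional for all $n>i\ge3$.
\end{prop}

\begin{proof}
A non-zero element $x\in H_{1,1}(F)$ is even and indecomposable, so it is not a zero divisor. Multiplication by $x^{i-3}$ embeds $H_{3,n-i+3}(F)$ in $H_{i,n}(F)$. As $4\le n-i+3\le d+2$, Theorem \ref{t1.3} applies.
\end{proof}

\begin{prop}\label{p3.2}
Let $F$ be as in Theorem \ref{t1.3} and $5\le n\le d+2$. Then $(\Q\otimes_{A(F)}N(F))_n$ is infinite-dimensional. In particular, the $A(\C)$-module
\[
\bigoplus_{n\ge1}H_{n+1}(GL_n(\C),GL_{n-1}(\C);\Q)
\]
requires infinitely many generators in every degree $n\ge5$.
\end{prop}

\begin{proof}
The algebra $A(F)$ is quadratic, so every decomposable element of homological degree three has weight three. Thus $\Harr_3(A(F))_n=H_{3,n}(F)$ for $n\ge4$. Now apply Theorems \ref{t1.2} and \ref{t1.3}.
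\end{proof}

Finally, we explain the role of the coefficients. Theorem \ref{t2.5}(2) shows that the syzygies of $A(F)$ account for those classes in $H^{n-1}(F,\Q(n))$ which cannot be deformed to zero along a line. Such classes give linear syzygies when $n=3$, and non-linear ones when $n\ge4$. Theorem \ref{t2.7} raises the weight by one. A class of weight three on a plane curve gives a linear syzygy over the function field of the curve; if the class does not lift to the plane, it forces a non-linear syzygy of weight four over $\Q(x,y)$.

With coefficients in $\mathbb{F}_\ell$, this source of syzygies disappears as soon as $F$ contains a primitive $\ell$-th root of unity. The norm residue theorem then identifies $H^{n-1}(F,\mathbb{F}_\ell(n))$ with $K^M_{n-1}(F)/\ell$. For $n\ge2$, a symbol $\{a_1,\ldots,a_{n-1}\}$ is deformed to zero by replacing $a_1$ with $1+t(a_1-1)$, so the analogue of $I_n(F)$ vanishes.

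\begin{remark}
Theorem \ref{t1.3} therefore neither proves nor disproves Positselski's conjecture modulo $\ell$. It does show that no proof of that conjecture can work equally for all coefficient fields. We also do not decide whether $A(F)$ is Koszul in positive characteristic, or for fields of transcendence degree one over $\Q$.
\end{remark}

\begin{thebibliography}{MVW}

\bibitem[Be]{Be} A. A. Beilinson, \textit{Higher regulators and values of $L$-functions}, J. Soviet Math. 30 (1985), 2036--2070.

\bibitem[Bo]{Bo} V. Bolbachan, \textit{On Goncharov's conjecture in next to Milnor degree}, arXiv:2404.06271.

\bibitem[BD]{BD} F. Brown and C. Duhr, \textit{A double integral of dlog forms which is not polylogarithmic}, arXiv:2006.09413.

\bibitem[De]{De} P. Deligne, \textit{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem[Dn]{Dn} C. Deninger, \textit{Higher regulators and Hecke $L$-series of imaginary quadratic fields I}, Invent. Math. 96 (1989), 1--69.

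\bibitem[EM]{EM} P. Elbaz-Vincent and S. M\"uller-Stach, \textit{Milnor $K$-theory of rings, higher Chow groups and applications}, Invent. Math. 148 (2002), 177--206.

\bibitem[GKR]{GKR} S. Galatius, A. Kupers and O. Randal-Williams, \textit{$E_\infty$-cells and general linear groups of infinite fields}, arXiv:2005.05620.

\bibitem[Ke]{Ke} M. Kerz, \textit{The Gersten conjecture for Milnor $K$-theory}, Invent. Math. 175 (2009), 1--33.

\bibitem[MM]{MM} J. W. Milnor and J. C. Moore, \textit{On the structure of Hopf algebras}, Ann. of Math. 81 (1965), 211--264.

\bibitem[MVW]{MVW} C. Mazza, V. Voevodsky and C. Weibel, \textit{Lecture notes on motivic cohomology}, Clay Math. Monographs 2, Amer. Math. Soc., 2006.

\bibitem[Po1]{Po1} L. Positselski, \textit{Koszul property and Bogomolov's conjecture}, Int. Math. Res. Not. 2005, no. 31, 1901--1936.

\bibitem[Po2]{Po2} L. Positselski, \textit{Mixed Artin--Tate motives with finite coefficients}, Moscow Math. J. 11 (2011), 317--402.

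\bibitem[Po3]{Po3} L. Positselski, \textit{Galois cohomology of a number field is Koszul}, J. Number Theory 145 (2014), 126--152.

\bibitem[PV]{PV} L. Positselski and A. Vishik, \textit{Koszul duality and Galois cohomology}, Math. Res. Lett. 2 (1995), 771--781.

\bibitem[SV]{SV} A. Suslin and V. Voevodsky, \textit{Bloch--Kato conjecture and motivic cohomology with finite coefficients}, in The arithmetic and geometry of algebraic cycles (Banff, 1998), Kluwer, 2000, 117--189.

\bibitem[Vo]{Vo} V. Voevodsky, \textit{Cohomological theory of presheaves with transfers}, in Cycles, transfers, and motivic homology theories, Ann. of Math. Studies 143, Princeton Univ. Press, 2000, 87--137.

\end{thebibliography}

\end{document}
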